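\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\C}{\mathcal{C}}

\begin{document}
\title{Blow up and global existence for the wave equation with combined nonlinearity in all space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $\Box u=|u_t|^p+|u|^q$ in $\R^n$ with small, smooth, compactly supported data. Han and Zhou showed that the two terms together can cause blow up when neither does alone, and their region is known to be optimal for $n=2,3$. We prove that their region and their lifespan bound are optimal for $n=4$, with no symmetry assumption. The proof also gives the Glassey conjecture in four dimensions. For every $n\ge5$ we find a further blow up region, in which a singularity is created at a zero of $u$ or $u_t$ and then focuses. We determine, for all $n$, exactly which pairs $(p,q)$ admit small global $C^1$ solutions. We do the same for radial solutions that may be unbounded at a subcritical rate; in this class the Glassey conjecture fails for some powers as soon as $n\ge8$.

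\par {\bf Keywords:} Semilinear wave equations; Combined effect; Glassey conjecture; Lifespan
\end{abstract}

\section{Introduction and Main Results}

We begin with what is known about the Cauchy problem
\begin{equation}\label{eq}
\left\{\begin{array}{l}
\Box u=F:=|u_t|^p+|u|^q,\qquad x\in\R^n,\ t>0,\\[1mm]
t=0:\quad u=\eps f(x),\quad u_t=\eps g(x),
\end{array}\right.
\end{equation}
where $n\ge2$, $p,q>1$, and $f,g\in C_0^\infty(\R^n)$ are supported in $|x|\le1$. Solutions are understood in the sense of distributions and are supported in $|x|\le t+1$. We write $r=|x|$, $\pa=(\pa_t,\nabla)$ and
$$m=\frac{n-1}2,\qquad p_0=1+\frac2{n-1},\qquad q_0=\frac{n+1+\sqrt{n^2+10n-7}}{2(n-1)}.$$

Let $f,g\ge0$ and $g\not\equiv0$, and consider solutions with $(u,u_t)\in C([0,T);H^1\times L^{\max(2,p)})$. They blow up for all small $\eps$ if $p\le p_0$ or $q\le q_0$. This was first proved for each term separately \cite{Si,YZ,Z}; for \eqref{eq} see \cite{HWY2,ISW}. Han and Zhou \cite[Theorem 1.2]{HZ} discovered that they also blow up when
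\begin{equation}\label{HZ}
p>p_0,\qquad q>q_0,\qquad (q-1)((n-1)p-2)<4,
\end{equation}
and that the lifespan is then at most a constant times
$$T_\eps=\eps^{-\frac{2p(q-1)}{2q+2-(n-1)p(q-1)}}.$$
The pairs that remain are those with
\begin{equation}\label{G}
p>p_0,\qquad q>q_0,\qquad (q-1)((n-1)p-2)\ge4.
\end{equation}

Hidano, Wang and Yokoyama \cite{HWY2} asked whether there is any further blow up. For $n=2,3$ they proved that \eqref{G} gives global solutions with $(u,u_t)\in C(H^3\times H^2)$, and that $T_\eps$ is sharp under \eqref{HZ}; see also \cite{DFW}. They did not treat $n\ge4$, because there even the Glassey conjecture, that $\Box u=|u_t|^p$ has small global solutions for $p>p_0$, was open. That conjecture is known for $n=2,3$ \cite{HT,Tz}, and for radial data when $p<n/(n-2)$ \cite{HWY1}. For general data and $n\ge4$ it is still listed as open in \cite{DW}; see also \cite{DLW}.

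The aim of this paper is to answer the question of \cite{HWY2} in every dimension. The answer involves two numbers,
$$\sigma=\min\big(\{p,q\}\setminus2\mathbb N\big),\qquad \kappa=\min\Big(\frac1{p-1},\frac{q+1}{q-1}\Big),$$
with $\sigma=\infty$ if $p$ and $q$ are both even integers. Thus $\sigma$ is the smoothness of the nonlinearity, and $r^{-\kappa}$ is the mildest singularity of $\pa u$ that is scale invariant for one of its two terms.

We use two classes of solutions. A \emph{$C^1$ solution} belongs to $C^1([0,T)\times\R^n)$. By the energy inequality it is unique, and hence radial if the data are radial. A \emph{subcritical solution} is a radial solution that is $C^1$ for $x\neq0$ and such that, on each compact time interval, $r^k\pa u$ is bounded for some $k<\min(\kappa,m)$. Both classes are contained in the class used in \cite{HZ}.

Our first theorem enlarges the blow up region.

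\begin{theorem}\label{T1}
Suppose that $\sigma\le m$, and let $E\subset(0,\infty)$ be countable. There are radial data $f,g$ such that, for every $\eps\in E$ and every $T>0$:

{\rm(i)} problem \eqref{eq} has no $C^1$ solution on $[0,T)$;

{\rm(ii)} if $\sigma+\kappa\le m$, it has no subcritical solution on $[0,T)$.

\noindent When $\sigma=p$ the data can be taken nonnegative.
\end{theorem}

The next two theorems show that both conditions are sharp.

\begin{theorem}\label{T2}
Let $n\ge2$. Problem \eqref{eq} has a global $C^1$ solution for all data $f,g$ and all $0<\eps<\eps_0(f,g)$ if and only if
$$\eqref{G}\ \text{ holds and }\ \sigma>\frac{n-1}2.$$
If $n=4$ and \eqref{HZ} holds, there is a $C^1$ solution on $[0,cT_\eps]$ for all small $\eps$, where $c=c(f,g)>0$.
\end{theorem}

\begin{theorem}\label{T3}
Let $n\ge4$. Problem \eqref{eq} has a global subcritical solution for all radial data $f,g$ and all $0<\eps<\eps_0(f,g)$ if and only if
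$$\eqref{G}\ \text{ holds and }\ \sigma+\kappa>\frac{n-1}2.$$
If \eqref{HZ} holds, $\sigma+\kappa>m$ and the data are radial, there is a subcritical solution on $[0,cT_\eps]$ for all small $\eps$, where $c=c(f,g)>0$.
\end{theorem}

For $n\le4$, condition \eqref{G} implies $\sigma>m$. The situation is therefore as in Table \ref{tab}.

\begin{table}[ht]
\centering
\caption{Small data global existence for pairs $(p,q)$ satisfying \eqref{G}}\label{tab}
\medskip
\begin{tabular}{|c|c|c|}
\hline
 & general data, $C^1$ solutions & radial data, subcritical solutions\\ \hline
$n=2,3$ & always \cite{HWY2} & always \cite{HWY2}\\ \hline
$n=4$ & always & always\\ \hline
$n\ge5$ & if and only if $\sigma>m$ & if and only if $\sigma+\kappa>m$\\ \hline
\end{tabular}
\end{table}

\begin{remark}
For every $n\ge5$ the region \eqref{G} contains pairs with $\sigma+\kappa\le m$: take $q_0<q<2$ and $p$ large. This is a second combined effect. For example, when $n=5$ both $\Box u=|u_t|^6$ and $\Box u=|u|^{9/5}$ have small global solutions, the first by the classical theory for smooth nonlinearities and the second by \cite{GLS}. Yet $\Box u=|u_t|^6+|u|^{9/5}$ need not have even a local subcritical solution.
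\end{remark}

\begin{remark}
Under \eqref{HZ} with $n\ge4$ we have $\sigma+\kappa=p+\frac1{p-1}$. This exceeds $m$ throughout \eqref{HZ} when $n\le8$, so the bound $T_\eps$ of \cite{HZ} is then sharp for radial data. For $n\ge9$ there is a part of \eqref{HZ} in which Theorem \ref{T1} replaces this bound by $0$, for suitable nonnegative data and $\eps\in E$.
\end{remark}

\begin{remark}
The proofs apply to $\Box u=|u_t|^p$ on deleting every term and condition that involves $q$. They give the following for $p>p_0$.

{\rm(a)} Small global $C^1$ solutions exist for all data if and only if $p$ is an even integer or $p>\frac{n-1}2$. In particular the Glassey conjecture holds for $n=4$.

{\rm(b)} For $n\ge4$, small global subcritical solutions exist for all radial data if and only if $p$ is an even integer or $(p-1)(n-1-2p)<2$. This holds for all $p>p_0$ when $n\le7$. For $n=8$ it fails exactly when $p\in[\frac32,3]\setminus\{2\}$.
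\end{remark}

\begin{remark}
Theorem \ref{T1} concerns specially constructed data and a prescribed countable set of $\eps$. It does not exclude weak solutions outside the two classes above. We also leave open the existence of unbounded solutions for nonradial data when $n\ge5$ and $\sigma\le m$.
\end{remark}

That a power nonlinearity destroys smoothness at the zeros of a solution was used for heat and Schr\"odinger equations by Cazenave, Dickstein and Weissler \cite{CDW} and by Pineau and Taylor \cite{PT}; the latter deduce ill-posedness in high dimensions. Nonlinear focusing of spherical pulses was studied by Carles and Rauch \cite{CR}. Our blow up proof joins these two effects by placing the zeros on an incoming light cone. The existence proofs use Klainerman's hyperboloids \cite{Kl} in the form given by Tataru \cite{Ta}, and radial weighted estimates in the tradition of Kubo and Kubota \cite{KK}. As in \cite{HWY2}, the critical curve is reached by allowing $u$ to decay more slowly than a free wave.

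Section 2 contains the preliminary lemmas. Sections 3, 4 and 5 contain the proofs of Theorems \ref{T1}, \ref{T2} and \ref{T3}.

\section{Preliminaries}

For $\gamma=J+\alpha$ with $J\ge0$ an integer and $0<\alpha\le1$, let $\C^\gamma$ be the H\"older space $C^{J,\alpha}$, and let $\C^0=L^\infty$. On a ball we have the interpolation inequality $\|w\|_{\C^\gamma}\les\|w\|_\infty^{1-\gamma/\gamma'}\|w\|_{\C^{\gamma'}}^{\gamma/\gamma'}$ for $\gamma\le\gamma'$.

\begin{lemma}\label{comp}
Let $p>1$ and let $w$ be real valued.

{\rm(i)} If $0\le\gamma\le p$, then $\||w|^p\|_{\C^\gamma}\les\|w\|_\infty^{p-1}\|w\|_{\C^\gamma}$ on the unit ball in any dimension.

{\rm(ii)} {\rm(see \cite{Ka})} If $0<s<p+\frac12$, then $\||w|^p\|_{H^s(\R^n)}\les\|w\|_\infty^{p-1}\|w\|_{H^s(\R^n)}$.

\noindent If $p$ is an even integer, no upper bound on $\gamma$ or $s$ is needed.
\end{lemma}

\begin{proof}
For (i), normalize $\|w\|_\infty=1$. The case $\gamma\le1$ is clear. For $\gamma>1$, the function $|\cdot|^p$ belongs to $\C^\gamma[-1,1]$, so the composition estimate in \cite[Appendix A]{Ho} gives the bound $C(1+\|w\|_{\C^1}^\gamma+\|w\|_{\C^\gamma})$. Interpolation finishes the proof. Part (ii) is Kateb's theorem for the space $B^s_{2,2}=H^s$. For even $p$ both parts are the usual product estimates.
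\end{proof}

\begin{lemma}\label{kernel}
Let $\varphi\in C_0^\infty(0,\infty)$, $\ell>0$ and $N>0$. For radial $w$,
$$|\varphi(\ell|D|)e^{it|D|}w(r)|\les(r+\ell)^{-m}\sum_{\pm,\pm}\int_0^\infty\frac1\ell\Big(1+\frac{|t\pm r\pm\rho|}\ell\Big)^{-N}\frac{\rho^{2m}|w(\rho)|}{(\rho+\ell)^m}\,d\rho .$$
\end{lemma}

\begin{proof}
With respect to $\rho^{2m}d\rho$, the kernel is $c\int\varphi(\ell\xi)e^{it\xi}j(r\xi)j(\rho\xi)\xi^{2m}d\xi$. Here
$$j(y)=\int_{S^{n-1}}e^{iy\omega_1}d\omega=\sum_\pm e^{\pm iy}j_\pm(y),\qquad |j_\pm^{(i)}(y)|\les(1+y)^{-m-i}.$$
Integrate by parts in $\xi$.
\end{proof}

We next fix some exponents. If $0\le k<\kappa$, there are $k'>0$ and $0<\theta<1$ such that
\begin{equation}\label{kk}
k'\ge k-1,\qquad kp\le k+1-\theta,\qquad k'q\le k+1-\theta .
\end{equation}
Indeed, take $k'=k-1$ if $k>1$, and $k'$ small otherwise.

The remaining notation is for Sections 4 and 5, where $n\ge4$. Put
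$$\nu_p=m(p-1)-1,\qquad \nu_q=\frac2{q-1}-m.$$
Then $p>p_0$ means $\nu_p>0$, $q>q_0$ means $\nu_q<1/q$, and the last inequality in \eqref{G} means $\nu_p\ge\nu_q$.

Under \eqref{G}, choose $\mu=\nu\in(0,1/q)$ with $\nu_q\le\nu\le\nu_p$, and let $T=\infty$. Under \eqref{HZ}, let $\mu=\nu_q$, $\nu=\nu_p$ and $T=cT_\eps=c\eps^{-p/(\mu-\nu)}$. In both cases $\beta:=1-\mu(q-1)$ satisfies
\begin{equation}\label{exp}
0<\nu\le\mu<\beta<1<m,\qquad m(p-1)\ge1+\nu,\qquad m(q-1)\ge1+\beta .
\end{equation}
Define
$$\Theta(S)=M\eps S^{-\mu}+L\eps^pS^{-\nu}.$$
Let $\delta=M\eps+L\eps^p$ under \eqref{G}, and $\delta=M\eps+L(10c)^{\mu-\nu}$ under \eqref{HZ}. Then
\begin{equation}\label{Th}
\Theta(S)^{q-1}\le\delta^{q-1}S^{\beta-1}\qquad(0<S<10T).
\end{equation}
We choose $M$ large, then $L$ large, then $c$ small, then $\eps$ small. In this way $L\eps^p\le M\eps\le1$ and $T\ge10$, and
\begin{equation}\label{small}
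\varsigma:=M^{-1}+M^pL^{-1}+(M\eps)^{p-1}+\delta^{q-1}
\end{equation}
is as small as we wish. Implicit constants do not depend on $M,L,c,\eps$.

\section{The proof of Theorem \ref{T1}}

We first construct small smooth data for which $u_t$ or $u$ vanishes on a segment of the cone $t+r=r_0$. We then show that the resulting singularity is too strong to pass through the vertex.

\begin{lemma}\label{data}
Let $0<r_0\le\frac12$, and put $t=\xi-\zeta$, $r=r_0-\xi-\zeta$. There is $0<h<r_0/20$ such that, for every small $\eta>0$, the equation in \eqref{eq} has a radial $C^1$ solution $u=\eta U$ on $Q=\{0\le\xi,\zeta\le h\}$ with the following properties. Here $Z=U_t$ if $\sigma=p$, and $Z=U$ otherwise.

{\rm(a)} $Z\ge\zeta/2$ in $Q$, and $Z(\xi,0)=0$ for $h/2\le\xi\le h$.

{\rm(b)} On $t=0$, $U$ and $U_t$ are smooth functions of $r\in[r_0-2h,r_0]$. Each of their derivatives is bounded, and $|U|,|U_t|$ are bounded away from zero, uniformly in $\eta$. If $\sigma=p$, both are positive.
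\end{lemma}

\begin{proof}
Put $X=U_\xi$, $W=U_\zeta$ and $V=U_t=(X-W)/2$. The equation reads
\begin{equation}\label{gour}
X_\zeta=W_\xi=G:=\frac mr(X+W)-\eta^{p-1}|V|^p-\eta^{q-1}|U|^q .
\end{equation}
For $0<\lambda\le h$ let $\alpha(\xi)=\lambda+\exp(-1/(h/2-\xi))$, where the exponential is read as $0$ for $\xi\ge h/2$. For all $i\ge0$ and $\epsilon>0$ we have $|\alpha^{(i)}|\les\alpha^{1-\epsilon}$, uniformly in $\lambda$.

We prescribe $U$ on two sides of $Q$. If $\sigma\ne p$, take
$$U(\xi,0)=\alpha(\xi),\qquad U(0,\zeta)=\alpha(0)+\zeta.$$
If $\sigma=p$, take $U(0,\zeta)=1-\zeta^2$. On $\zeta=0$ define $U$ by the ordinary differential system $U_\xi=X$, $W_\xi=G$ with $X=W+2\alpha$, starting from $U=1$, $W=0$. In both cases any solution with these boundary values has $Z(\xi,0)=\alpha(\xi)$.

The function $G$ is $C^1$ in $(r,U,X,W)$. So for small $h$, Picard iteration gives a solution bounded in $C^2(Q)$, uniformly in $h,\eta,\lambda$. In the first case $X=O(h)$ and $W=1+O(h)$. In the second case $U=1+O(h)$ and $X,W=O(h)$. Differentiating $W_\xi=G$ in $\zeta$ then gives $W_\zeta=-2+O(h)$, so that
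$$V_\zeta=\tfrac12(G-W_\zeta)=1+O(h+\eta^{q-1}).$$
Fix $h$ small and let $\eta$ be small. In both cases $Z\ge\alpha(\xi)+\zeta/2>0$, and the other one of $U,V$ stays away from zero. In particular the solution is smooth.

Say that a function $w$ has order $j$ if $\pa_\xi^iw$ and $\pa_\zeta\pa_\xi^iw$ are bounded for $i\le j$, uniformly in $\eta,\lambda$. Suppose that $U,X,W$ have order $j$; this is true for $j=0$. Then
$$|\pa_\xi^iZ|\le|\alpha^{(i)}|+C\zeta\les Z^{1-\epsilon}\qquad(i\le j).$$
Each term $Z^{\sigma-l}\,\pa_\xi^{i_1}Z\cdots\pa_\xi^{i_l}Z$ with all $i_1,\dots,i_l\le j$ is therefore $O(Z^{\sigma-l\epsilon})$, and its $\zeta$ derivative is $O(Z^{\sigma-1-l\epsilon})$. Since $\sigma>1$, it follows that $G$ has order $j$. By $U_\xi=X$ and $W_\xi=G$, the functions $U,W$ have order $j+1$. The same bounds give
$$\pa_\zeta\pa_\xi^{j+1}X=O(1)\,\pa_\xi^{j+1}X+O(1),$$
and $\pa_\xi^{j+1}X$ is bounded on $\zeta=0$. So $X$ also has order $j+1$. By induction all $\xi$ derivatives are uniformly bounded.

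On the triangle $\xi\le\zeta$ the function $Z$ has a uniform positive lower bound, so $G$ is uniformly smooth in its arguments there. We now induct on the number of $\zeta$ derivatives. The functions $U$ and $X$ gain one from $U_\zeta=W$ and $X_\zeta=G$. The next $\zeta$ derivative of $W$ then solves a linear differential equation in $\xi$, with bounded values at $\xi=0$. Hence all derivatives are uniformly bounded on the triangle, which contains the segment $t=0$. Letting $\lambda\to0$ along a subsequence proves the lemma.
\end{proof}

\begin{lemma}\label{focus}
Suppose that smooth radial Cauchy data agree on $[r_0-2h,r_0]$ with those of the solution in Lemma \ref{data}. Let $0\le k<\kappa$, $k\le m-\sigma$ and $a_0\in\R$. Then no radial solution on $[0,r_0)$ with these data is $C^1$ for $x\ne0$ and satisfies
\begin{equation}\label{hyp}
r^k\big(|u_t-a_0|+|u_r|\big)\to0\qquad\text{as }(t,r)\to(r_0,0).
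\end{equation}
\end{lemma}

\begin{proof}
Suppose that $u$ is such a solution. Use the null coordinates $r=\rho+z/2$, $t=r_0-\rho+z/2$, and put
$$a=u_t+u_r-a_0,\qquad b=u_t-u_r-a_0,\qquad A=r^ma .$$
Then $u_t=a_0+(a+b)/2$ and
\begin{equation}\label{sys}
\pa_\rho A=mr^{m-1}b-r^mF,\qquad 2\pa_zb=\frac mr(a-b)+F,\qquad 2\pa_zu=a+a_0 .
\end{equation}

\emph{Step 1: regularity in $z$.} Near $(t,r)=(0,r_0)$ neither $u$ nor $u_t$ vanishes, so $u$ is smooth there. Fix $\rho_0\in(r_0-h/2,r_0)$ and $z_0>0$ such that the segment $\rho=\rho_0$, $|z|\le z_0$ lies in this neighbourhood and in $t>0$.

Consider a rectangle $\rho_1\le\rho\le\rho_0$, $|z|\le\min(z_0,\rho_1)$, with $\rho_1>0$. Suppose that $A$ is $\C^\gamma$ in $z$, uniformly in $\rho$, where $0\le\gamma\le\sigma$. By the last two equations in \eqref{sys}, $b$ and $u$ are then $\C^{\gamma+1}$ in $z$. The first equation is an ordinary differential equation in $\rho$ with parameter $z$, so $A$ is $\C^{\min(\gamma+1,\sigma)}$ in $z$. Starting from $\gamma=0$, we find that $A\in\C^\sigma$ and $b,u\in\C^{\sigma+1}$ in $z$, uniformly on each such rectangle.

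\emph{Step 2: the singularity persists.} Since $|z|^\sigma$ is not a polynomial, there is a finite signed measure $\pi$ on $[-1,1]$ that annihilates polynomials of degree at most $\sigma$ and has $\int|z|^\sigma d\pi=1$. Put
$$\Lambda_\ell w=\ell^{-\sigma}\int w(\ell z)\,d\pi(z).$$
This is bounded for $w\in\C^\sigma$, and tends to $0$ as $\ell\to0$ if $w\in\C^\gamma$ for some $\gamma>\sigma$.

For $w\in\C^\sigma$ and smooth $\chi$ we have, as $\ell\to0$,
\begin{equation}\label{chain}
\begin{split}
\Lambda_\ell(\chi w)&=\chi(0)\Lambda_\ell w+o(1),\\
\Lambda_\ell|w|^p&=p|w(0)|^{p-2}w(0)\,\Lambda_\ell w+\mathbf 1_{\{p=\sigma,\ w(0)=0\}}|w'(0)|^p+o(1),
\end{split}
\end{equation}
and likewise with $q$ in place of $p$. To see this, write $w=P+O(|z|^\sigma)$ with $P$ a polynomial. The first formula follows at once. If $w(0)\ne0$ or $p$ is even, then $|P|^p$ is smooth near $0$ and
$$|w|^p=|P|^p+p|w(0)|^{p-2}w(0)(w-P)+o(|z|^\sigma).$$
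Otherwise $p\ge\sigma$ and $|w|^p=|w'(0)|^p|z|^p+o(|z|^p)$. This proves \eqref{chain}.

Let $K_\ell(\rho)=\Lambda_\ell A(\rho,\cdot)$. By \eqref{sys}, \eqref{chain} and Step 1,
$$-K_\ell'=\tfrac p2|u_t|^{p-2}u_t\,K_\ell+B+o(1),$$
where
$$B=\rho^m\big(\mathbf 1_{\{p=\sigma,\,u_t=0\}}|\pa_zu_t|^p+\mathbf 1_{\{q=\sigma,\,u=0\}}|\pa_zu|^q\big)\ge0$$
and the coefficients are evaluated at $z=0$. The error tends to zero for each $\rho$ and is bounded on compact subintervals of $(0,\rho_0]$. Also $K_\ell(\rho_0)\to0$. By dominated convergence,
$$K(\rho):=\lim_{\ell\to0}K_\ell(\rho)=\int_\rho^{\rho_0}B(\rho')\exp\Big(\int_\rho^{\rho'}\tfrac p2|u_t|^{p-2}u_t\Big)d\rho' .$$

By uniqueness in the domain of dependence, $u=\eta U$ on $Q\cap\{t\ge0\}$. So Lemma \ref{data}(a) gives $B>0$ for $r_0-h\le\rho\le r_0-h/2$. Moreover $|u_t|^{p-1}\les\rho^{-k(p-1)}$ on $z=0$, and this is integrable. Therefore
\begin{equation}\label{pos}
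\liminf_{\rho\to0}K(\rho)>0 .
\end{equation}

\emph{Step 3: estimates near the vertex.} For small $\rho$ let $\|w\|_\gamma$ be the $\C^\gamma[-1,1]$ norm of $z\mapsto w(\rho,\rho z)$. By \eqref{hyp},
$$\omega(\rho):=\rho^k(\|a\|_0+\|b\|_0)\to0\qquad(\rho\to0).$$
Take $k',\theta$ from \eqref{kk}. Integrating $\pa u$ gives $\|u\|_0\les\rho^{-k'}$, and then \eqref{sys} gives $\|u\|_\sigma\les\rho^{-k'}D$, where $D=1+\rho^k\|a\|_\sigma$. Lemma \ref{comp}(i) yields
$$\rho^{k+1}\|F\|_\sigma\les\rho^\theta\big(D+\rho^k\|b\|_\sigma\big).$$
The equation for $b$ now gives $\rho^k\|b\|_{\sigma+1}\les D+\rho^k\|b\|_\sigma$. The last term is absorbed by interpolation, so $\rho^k\|b\|_{\sigma+1}\les D$. Fix $0<\epsilon<1$ such that $(\sigma,\sigma+\epsilon]$ contains no integer. Interpolating once more,
\begin{equation}\label{bF}
\rho^k\|b\|_{\sigma+\epsilon}\les\omega(\rho)^{\frac{1-\epsilon}{\sigma+1}}D,\qquad \rho^{k+1}\|F\|_\sigma\les\rho^\theta D .
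\end{equation}

Write $\sigma=J+\alpha$ with $J$ an integer and $0<\alpha\le1$. Let $[w]_\ell$ be the infimum, over polynomials $P$ of degree at most $\sigma$, of the $\alpha$-H\"older seminorm of $(w-P)^{(J)}$ on $[-\ell,\ell]$. This seminorm increases with $\ell$ and controls $|\Lambda_\ell w|$. For $\ell\le\rho$ it satisfies
$$[w]_\ell\les\rho^{-\sigma}\|w\|_\sigma,\qquad [w]_\ell\les(\ell/\rho)^\epsilon\rho^{-\sigma}\|w\|_{\sigma+\epsilon},\qquad \|w\|_\sigma\les\|w\|_0+\rho^\sigma[w]_\rho .$$
Put $N(\rho)=1+[A(\rho,\cdot)]_\rho$, which is locally bounded by Step 1. The third inequality and $k\le m-\sigma$ give $\rho^{m-k-\sigma}D\les N(\rho)$. Hence, by \eqref{sys} and \eqref{bF},
$$[\pa_\rho A(\rho,\cdot)]_\ell\les\frac1\rho\Big((\ell/\rho)^\epsilon\,\omega(\rho)^{\frac{1-\epsilon}{\sigma+1}}+\rho^\theta\Big)N(\rho)\qquad(\ell\le\rho).$$
Integrating from $\ell$ to $\rho$, we obtain
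\begin{equation}\label{key}
[A(\ell,\cdot)-A(\rho,\cdot)]_\ell\le\omega_1(\rho)\sup_{[\ell,\rho]}N,
\end{equation}
where $\omega_1(\rho)\to0$ as $\rho\to0$ and $\omega_1$ does not depend on $\ell$.

Fix $\rho$ with $\omega_1(\rho)\le\frac12$. Then $N(\ell)\le N(\rho)+\frac12\sup_{[\ell,\rho]}N$ for all $\ell\le\rho$, so $N$ is bounded near $0$. Using \eqref{key} again, for all small $\rho$ and $\ell\le\rho$,
$$|K_\ell(\rho)|\le|K_\ell(\ell)|+C\omega_1(\rho)\les\ell^{m-k-\sigma}\omega(\ell)+\omega_1(\rho).$$
Letting $\ell\to0$ gives $|K(\rho)|\les\omega_1(\rho)$, which contradicts \eqref{pos}.
\end{proof}

We can now prove the theorem. Let $(\eps_j)_{j\ge1}$ be a sequence in which each element of $E$ occurs infinitely often. Apply Lemma \ref{data} with $r_0=r_j=2^{-j}$. By (b), the data of $\eta U$ extend to radial functions $f_j,g_j\in C_0^\infty$ supported in $0.8r_j<r<1.1r_j$, with $C^j$ norms $O(\eta)$. They can be taken nonnegative if $\sigma=p$. Choose $\eta=\eta_j$ so that these norms are at most $2^{-j}\eps_j$, and set
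$$(f,g)=\sum_j\eps_j^{-1}(f_j,g_j).$$
The supports are disjoint and the series converges in $C^\infty$.

Given $\eps\in E$ and $T>0$, choose $j$ with $\eps_j=\eps$ and $r_j<T$. Lemma \ref{focus} applies to the data $\eps(f,g)$ with $r_0=r_j$. A $C^1$ solution would be radial and would satisfy \eqref{hyp} with $k=0$ and $a_0=u_t(r_j,0)$. This proves (i). A subcritical solution would satisfy \eqref{hyp} with $a_0=0$ and some $k<\kappa$, and in case (ii) we have $\kappa\le m-\sigma$. This proves (ii). \qed

\section{The proof of Theorem \ref{T2}}

Necessity follows from the blow up results quoted in Section 1 and from Theorem \ref{T1}(i) with $E=\{1,\frac12,\frac13,\dots\}$. Sufficiency for $n=2,3$ is \cite[Theorem 1.1]{HWY2}. So let $n\ge4$ and $\sigma>m$, and assume \eqref{G} or \eqref{HZ}. (For $n=4$, \eqref{HZ} implies $\sigma>m$.) Fix $s$ with
$$\tfrac n2<s<\sigma+\tfrac12 .$$

Shift time so that the data are given at $t=2$. The solution is then supported in $r\le t-1$. If $T<\infty$, multiply $F$ by $\chi(t/T)$, where $\chi$ is smooth, equals $1$ on $[0,2]$ and vanishes on $[3,\infty)$. It suffices to solve the resulting equation globally.

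Write $t=e^\tau\cosh d$ and $r=e^\tau\sinh d$, where $d$ is the distance from the origin of the hyperbolic space $\mathbb H^n$. Put
$$\phi=e^{m\tau}u,\qquad \psi=e^{(m+1)\tau}(\cosh d)^{-1}\pa u,\qquad H=e^{(m+2)\tau}\Box u .$$
Then
\begin{equation}\label{hypeq}
\phi_{\tau\tau}-\Delta_{\mathbb H}\phi-m^2\phi=H,
\end{equation}
and the support condition becomes $d\le\tau$. Let $\tau_0=\log3$.

Let $\mathcal A_1=\{d<2\}$, and $\mathcal A_j=\{|d-j|<1\}$ for $j\ge2$. We identify the latter sets with $(-1,1)\times S^{n-1}$ and define
$$\|h\|_{j,s}=e^{mj}\|h\|_{H^s(\mathcal A_j)},\qquad S=e^{\tau-j},\qquad R=e^{\tau+j}.$$
On $\mathcal A_j$ we have $S\approx t-r$ and $R\approx t+r$. Only pairs $(\tau,j)$ with $S\ge e^{-1}$ meet the support.

Let $\Omega$ denote the rotations and the Lorentz boosts. The boosts are $\omega_i\pa_d+\coth d\,(\nabla_\omega)_i$. So for integer $l$ we have, uniformly in $j$,
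$$\|h\|_{j,l}\approx\sum_{|\alpha|\le l}\|\Omega^\alpha h\|_{L^2(\mathcal A_j)},$$
where $L^2$ refers to the hyperbolic volume. The Sobolev embedding and Lemma \ref{comp}(ii), applied in charts, give
\begin{equation}\label{alg}
\|h\|_{L^\infty(\mathcal A_j)}\les e^{-mj}\|h\|_{j,s},\qquad \||h|^p\|_{j,s}\les e^{-m(p-1)j}\|h\|_{j,s}^p,
\end{equation}
and likewise for $q$.

\begin{lemma}\label{lin}
Let $0<\lambda<m$, $\theta>0$ and $l\in\{0,s\}$. Let $\phi$ solve \eqref{hypeq} with zero data at $\tau_0$. Suppose that $H$ is supported in $d\le\tau$ and that
$$\|H(\tau)\|_{j,l}\le R^{-\lambda}\big(S^{-\theta}+(S/R)^\theta\big)\qquad\text{for all }\tau,j.$$
Then $\|\psi(\tau)\|_{j,l}\les1$ and $\|\phi(\tau)\|_{j,l}\les jS^{-\lambda}$.
\end{lemma}

\begin{proof}
First consider the free solution with data $(0,h)$ at time $\tau'$, where $h$ is supported in $\mathcal A_{j'}$. Write $S',R'$ for the values of $S,R$ at $(\tau',j')$. We claim that
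\begin{equation}\label{imp}
\|\psi(\tau)\|_{j,l}\les\|h\|_{j',l},\qquad \|\phi(\tau)\|_{j,l}\les j\min\big(1,(R'/S)^m\big)\|h\|_{j',l}.
\end{equation}

In terms of $w=r^mu=(\sinh d)^m\phi$, the conserved energy is
$$\int_0^\infty\!\!\int_{S^{n-1}}\Big(w_\tau^2+w_d^2+\frac{m(m-1)w^2+|\nabla_\omega w|^2}{\sinh^2d}\Big)\,d\omega\,\mathrm dd=\|h\|_{L^2}^2 .$$
All its terms are nonnegative, and $m(m-1)>0$. We have
$$e^\tau w_t=\cosh d\,w_\tau-\sinh d\,w_d,\qquad e^\tau w_r=\cosh d\,w_d-\sinh d\,w_\tau,\qquad e^\tau/r=1/\sinh d.$$
So the energy controls $\|\psi\|_{L^2}^2$. Integrating $w_d$ from $d=0$ gives $\|\phi\|_{L^2(\mathcal A_j)}\les j\|h\|_{L^2}$.

Now let $S\ge CR'$ with $C$ large, that is, $\tau-\tau'\ge j+j'+\log C$. Inside the light cone the fundamental solution of $\Box$ is $c_n(t^2-r^2)^{-m}$, with $c_n=0$ for odd $n$. Hence, for $y\in\mathcal A_j$,
$$|\phi(\tau,y)|\les\int\frac{|h(y')|\,dy'}{(\cosh(\tau-\tau')-\cosh{\rm dist}(y,y'))^m}\les e^{-m(\tau-\tau')}e^{mj'}\|h\|_{L^2}.$$
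Since $\mathcal A_j$ has volume $O(e^{2mj})$, this proves \eqref{imp} for $l=0$.

The fields $\Omega$ are tangent to the hyperboloids and commute with \eqref{hypeq}. Their commutators with $\pa$ are constant combinations of $\pa$, and $|\Omega^\alpha\cosh d|\les\cosh d$. So \eqref{imp} holds for every integer $l\ge0$. It holds for $l=s$ by interpolation.

Finally, split $H$ by a partition of unity subordinate to the $\mathcal A_{j'}$, and use Duhamel's formula with $\log R'$ as the variable of integration. For fixed $R'$ we have $S'=R'e^{-2j'}\ge e^{-1}$, so the sum over $j'$ of $S'^{-\theta}+(S'/R')^\theta$ is bounded. The lemma follows from
$$\int_1^\infty R'^{-\lambda}\frac{dR'}{R'}\les1,\qquad \int_1^\infty\min\big(1,(R'/S)^m\big)R'^{-\lambda}\frac{dR'}{R'}\les S^{-\lambda}.\qedhere$$
\end{proof}

We first solve up to the hyperboloid $\tau=\tau_0$. The graphs $t=2+z(\sqrt{9+r^2}-2)$, $0\le z\le1$, foliate the intervening region. They are uniformly spacelike on its compact part $r\le t-1$. By the standard $H^s$ energy inequality for this foliation and Lemma \ref{comp}(ii), the Picard iterates are $O(\eps)$ in $H^{s+1}\times H^s$ on each leaf when $\eps$ is small. They converge in the energy norm. We obtain a $C^1$ solution whose data at $\tau_0$ are $O(\eps)$ in $H^{s+1}\times H^s$ and are supported in $d\le\tau_0$.

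Let $\phi^0$ be the free solution of \eqref{hypeq} with these data. It is $O(\eps)$ in $H^{s+1}\times H^s$ for $\tau\le\tau_0+1$. Multiply it by a smooth function of $\tau$ that vanishes near $\tau_0$ and equals $1$ for $\tau\ge\tau_0+1$. Lemma \ref{lin} then gives
$$\|\psi^0\|_{j,s}\les\eps,\qquad \|\phi^0\|_{j,s}\les\eps jS^{-\mu}.$$

For functions on $\tau\ge\tau_0$ supported in $d\le\tau$, define
$$\|u\|_l=\sup_{\tau,j}\Big(\frac{\|\psi(\tau)\|_{j,l}}{M\eps}+\frac{\|\phi(\tau)\|_{j,l}}{j\,\Theta(S)}\Big).$$
Let $\Phi u$ solve the linear equation with the above data and with source $\chi F(u,u_t)$. Suppose that $\|u\|_s\le1$. By \eqref{alg} and \eqref{exp},
\begin{align*}
\big\|e^{(m+2)\tau}\chi|u_t|^p\big\|_{j,s}&\les e^{(m+2-(m+1)p)\tau}e^{(p-m(p-1))j}(M\eps)^p\\
&=(M\eps)^pR^{-\nu_p}S^{-(p-1)}\le(M\eps)^pR^{-\nu}S^{-(p-1)} .
\end{align*}
On the support of $\chi$ we may use \eqref{Th}, and so
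$$\big\|e^{(m+2)\tau}\chi|u|^q\big\|_{j,s}\les SR^{1-m(q-1)}j^q\Theta(S)^q\le\delta^{q-1}j^q(S/R)^\beta\,\Theta(S).$$
Since $S/R=e^{-2j}$ and $\beta>\mu\ge\nu$, the last expression is at most
$$C\delta^{q-1}\big(M\eps R^{-\mu}+L\eps^pR^{-\nu}\big)(S/R)^{(\beta-\mu)/2}.$$
Lemma \ref{lin}, with $\lambda=\mu$ and $\lambda=\nu$, now gives $\|\Phi u\|_s\les\varsigma$, where $\varsigma$ is defined in \eqref{small}.

For $\|u\|_s,\|\tilde u\|_s\le1$, use $\big||a|^p-|\tilde a|^p\big|\les(|a|+|\tilde a|)^{p-1}|a-\tilde a|$, its analogue for $q$, and the $L^\infty$ bound in \eqref{alg}. The same computation with $l=0$ gives
$$\|\Phi u-\Phi\tilde u\|_0\les\varsigma\|u-\tilde u\|_0.$$
By weak compactness, the ball $\|u\|_s\le1$ is complete for the distance $\|\cdot\|_0$. So for small $\varsigma$ the map $\Phi$ has a fixed point in this ball. Its source is locally bounded in $\tau$ with values in $H^s$, so $(\phi,\phi_\tau)$ is continuous in $H^{s+1}\times H^s$. As $s>n/2$, the solution is $C^1$. \qed

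\section{The proof of Theorem \ref{T3}}

Necessity follows as in Section 4, now with Theorem \ref{T1}(ii). For existence, assume $\sigma+\kappa>m$ and either \eqref{G} or \eqref{HZ}. Choose a noninteger $s$ with
$$\max(0,m-\kappa)<s<\min(\sigma,m).$$
Then $k=m-s$ satisfies $0<k<\min(\kappa,m)$. Take $k',\theta$ from \eqref{kk}; we may decrease $\theta$ when needed.

Let $P_\ell=\varphi(\ell|D|)$, $\ell\in2^{\mathbb Z}$, be a Littlewood--Paley decomposition. In this section we put
$$u_\ell=\ell^{-1}|P_\ell u|+|P_\ell u_t|,\qquad S=1+|t-r|,\qquad V_\lambda(r)=\min(r^{\theta-1},r^{-1-\lambda}).$$

\begin{lemma}\label{rad}
Let $0<\lambda<\beta$. Let $u$ solve $\Box u=F$ with zero data, where $F$ is radial, is supported in $r\le t+1$, and satisfies
$$r^m|F|\le S^{-1-\lambda}\Big(V_\lambda(r)+r^{-1}\min\big((r/S)^\theta,(S/r)^\beta\big)\Big).$$
Then $u_\ell\les(r+\ell)^{-m}(S+\ell)^{-1-\lambda}$ for all $\ell$.
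\end{lemma}

\begin{proof}
Extend $F$ by zero outside its time interval. By Lemma \ref{kernel} and Duhamel's formula,
\begin{equation}\label{conv}
u_\ell\les(r+\ell)^{-m}\sum_\pm\int_\R\frac1\ell\Big(1+\frac{|t\pm r-y|}\ell\Big)^{-N}I(y)\,dy,
\end{equation}
where
$$I(y)=\sum_\pm\int_0^\infty\min(1,\rho/\ell)^m\rho^m|F(y\pm\rho,\rho)|\,d\rho .$$
Let $Y=1+|y|$. On the line $t=y+\rho$ we have $S=Y$. On the line $t=y-\rho$ the support condition gives $\rho\le Y$, and $S\approx Y$ if $\rho\le Y/8$. Since $\lambda<\beta<m$, the portions on which $S\approx Y$ contribute at most
\begin{equation}\label{I}
CY^{-1-\lambda}\big((1+\ell)^{-\lambda}+\min(1,Y/\ell)^\beta\big).
\end{equation}
The remaining portion, where $Y/8\le\rho\le Y$, contributes at most
$$C\min(1,Y/\ell)^m\int_1^{3Y}S^{-1-\lambda}\big(Y^{-1-\lambda}+Y^{-1-\beta}S^\beta\big)\,dS,$$
and this is also bounded by \eqref{I}. Consequently
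$$I(y)\les Y^{-1-\lambda},\qquad \int I(y)\,dy\les(1+\ell)^{-\lambda}.$$
In \eqref{conv} put $z=t\pm r$, so that $1+|z|\ge S$. If $\ell\ge1+|z|$, use the integral bound. Otherwise use the pointwise bound for $|y-z|\le(1+|z|)/2$ and the integral bound elsewhere. In each case the integral in \eqref{conv} is $O((1+|z|+\ell)^{-1-\lambda})$.
\end{proof}

Let $\mathcal K$ be the set of radial $u$ on $0\le t\le T$, supported in $r\le t+1$, such that each $P_\ell u$ is $C^1$ and
\begin{align}
u_\ell&\le M\eps\,\ell^s(r+\ell)^{-m}&&(\ell\le1),\label{H}\\
u_\ell&\le(r+\ell)^{-m}\,\frac{\Theta(S+\ell)}{S+\ell}&&(\text{all }\ell).\label{L}
\end{align}
These weights vary slowly on the scale $\ell$. So each spatial derivative of $P_\ell u$ or $P_\ell u_t$ costs a factor $\ell^{-1}$. For $u\in\mathcal K$, let $\Phi u$ solve the linear equation with data $\eps(f,g)$ and source $F(u,u_t)$. We show that $\Phi u\in\mathcal K$.

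\emph{The free part.} Apply Lemma \ref{kernel} to $f,g$ if $\ell\ge1$, and to high powers of $\Delta$ applied to $f,g$ if $\ell\le1$. The free solution contributes at most $C\eps(r+\ell)^{-m}(S+\ell)^{-1-m}$ to $(\Phi u)_\ell$, with an extra factor $\ell^s$ when $\ell\le1$. This is at most $C/M$ times the right-hand sides of \eqref{H} and \eqref{L}.

\emph{The bound \eqref{H}.} For $|x|=r$, let $\|w\|_{(r)}$ be the $\C^s$ norm of $w$ on the ball $B(x,\frac12\min(r,1))$, rescaled to unit size. Sum \eqref{H} over $\ell\le1$ and \eqref{L} over $\ell>1$. As $s$ is not an integer, we get
\begin{equation}\label{loc}
\begin{gathered}
\|\pa u\|_{(r)}\les M\eps r^{-k},\qquad \|u\|_{(r)}\les M\eps r^{-k'}\qquad(r\le1),\\
\|\pa u\|_{(r)}+\|u\|_{(r)}\les M\eps r^{-m}\qquad(r\ge1).
\end{gathered}
\end{equation}
By Lemma \ref{comp}(i), \eqref{kk} and \eqref{exp},
$$\|F\|_{(r)}\les\varsigma M\eps\,\min(r,1)^s\,r^{-m}V_\nu(r).$$
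It follows that
$$|P_\ell F|\les\varsigma M\eps\,\ell^s(r+\ell)^{-m}V_\nu(r+\ell)\qquad(\ell\le1).$$
For $r\ge\ell$ this is seen by subtracting the Taylor polynomial of $F$ at $x$. The tails of the kernel, and the case $r\le\ell$, are controlled by the pointwise bound on $F$, which is locally integrable because $k+1<n$.

Now apply Lemma \ref{kernel} to $P_\ell F$, with a cutoff equal to $1$ on the support of $\varphi$, and integrate first in time. The Duhamel term contributes to $(\Phi u)_\ell$ at most
$$C\varsigma M\eps\,\ell^s(r+\ell)^{-m}\int_0^\infty V_\nu(\rho)\,d\rho .$$
The integral is finite, so $\Phi u$ satisfies \eqref{H} when $\varsigma$ is small.

\emph{The bound \eqref{L}.} Sum \eqref{L} separately over $\ell\le S$ and $\ell>S$, using $m>1$. For $u_t$, use \eqref{H} instead when $\ell^s<S^{-2}$. This gives
\begin{equation}\label{pt}
r^m|u|\les\Theta(S)\min(1,r/S),\qquad r^m|u_t|\les M\eps S^{-1-\nu}\log(2S).
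\end{equation}

For $r\ge1$ we estimate $|u_t|^p$ by \eqref{pt}. For $r\le1$ we use \eqref{pt} for $|u_t|^{1+\epsilon}$ and \eqref{loc} for $|u_t|^{p-1-\epsilon}$, with $\epsilon>0$ small. After decreasing $\theta$ we obtain
$$r^m|u_t|^p\les(M\eps)^pS^{-1-\nu}V_\nu(r).$$

Next, \eqref{kk} implies $k'(q-1)\le2-\theta$. So for $r\le1$, \eqref{loc} and \eqref{pt} give
$$r^m|u|^q\les\delta^{q-1}\frac{\Theta(S)}S\,r^{\theta-1}.$$
For $r\ge1$, \eqref{pt}, \eqref{Th} and \eqref{exp} give
$$r^m|u|^q\les\delta^{q-1}\frac{\Theta(S)}S\,r^{-1}\min\big((r/S)^{q-\beta},(S/r)^\beta\big).$$
We may assume that $\theta\le q-\beta$. By Lemma \ref{rad}, with $\lambda=\mu$ and $\lambda=\nu$, the Duhamel term contributes at most $C(M^pL^{-1}+\delta^{q-1})$ times the right-hand side of \eqref{L}. Thus $\Phi u\in\mathcal K$ when $\varsigma$ is small.

\emph{The fixed point.} Give $\mathcal K$ the topology of locally uniform convergence of $P_\ell u$ and $P_\ell u_t$ for each $\ell$. It is a complete convex set. By \eqref{H} and \eqref{L}, convergence in $\mathcal K$ implies locally uniform convergence of $u$ and $\pa u$ in $x\ne0$. By dominated convergence it implies convergence of $F$ in $L^1_{\rm loc}$, so $\Phi$ is continuous.

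The equation bounds $\pa_t^2P_\ell\Phi u$ locally uniformly, so $\Phi(\mathcal K)$ is relatively compact by the Arzel\`a--Ascoli theorem. The Schauder--Tychonoff theorem gives a fixed point. It is $C^1$ for $x\ne0$, and by \eqref{loc} it is a subcritical solution on $0\le t\le T$. \qed

\end{document}
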